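# Non-localized capillary water waves of size ε exist for time ε^{-8+δ}

Claude

*Autonomous unpublished manuscript*

**Abstract.** For two-dimensional pure capillary water waves of infinite depth, Ifrim and Tataru proved that Sobolev data of size ε have lifespan at least $c\varepsilon^{-2}$. On the real line we improve this to $\varepsilon^{-8+\delta}$, for every $\delta>0$ and sufficiently regular data. We assume no spatial localization, and at low frequency only the energy has to be small. Up to the δ, this is the time scale conjectured by Ifrim and Tataru for one-dimensional dispersive flows. At the exact regularity of their theorem we obtain $\varepsilon^{-3+\delta}$.

## 1. Introduction

Let the fluid occupy $\{y<\eta(t,x)\}$, $x\in\mathbb R$. Let ψ be the trace of the velocity potential and $G=G(\eta)$ the Dirichlet–Neumann operator. With $h=\eta_x$, the equations are

$$\eta_t=G\psi,\qquad \psi_t=\kappa-\tfrac12\psi_x^2+\frac{(G\psi+h\psi_x)^2}{2(1+h^2)},\qquad \kappa=\partial_x\frac{h}{\sqrt{1+h^2}}.\tag{1.1}$$

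Put
$$u=|D|\eta+i|D|^{1/2}\psi .$$
For small slopes, the conserved energy $\mathcal H=\int\frac12\psi G\psi+\sqrt{1+h^2}-1\,dx$ is comparable to $\|u\|_2^2$.

### Previous results

Ifrim and Tataru [IT1, Theorem 3] proved the lifespan $c\varepsilon^{-2}$ for data of size ε in their space $\dot{\mathcal H}^1\cap\dot{\mathcal H}^4$. In our variables this hypothesis is $\|u(0)\|_{H^3}\lesssim\varepsilon$. Ionescu and Pusateri [IP] obtained the same lifespan in a smaller space. Both papers construct global solutions for spatially localized data. Without localization, $\varepsilon^{-2}$ is, to my knowledge, the best known bound for (1.1) at any regularity.

For two-dimensional *gravity* waves, the known bounds are $\varepsilon^{-3}$ [BFP, W] and, on the line, $\varepsilon^{-4}$ [Z]. The almost global results [BD, BMM] concern periodic waves with positive gravity and almost every surface tension.

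Ifrim and Tataru conjectured that conservative cubic dispersive flows on the line have lifespan $\varepsilon^{-8}$. They proved this for Schrödinger-type models with phase rotation symmetry [IT3, IT4]. Ifrim, Pineau and Tataru [IPT] recently obtained global non-localized gravity waves in dimensions three and higher, leaving dimension two for future work.

### New results

**Theorem 1.** For every $\delta\in(0,1)$ and $r\ge3$ there are $N,C,\varepsilon_0>0$ with the following property. If $(\eta,\psi)(0)\in H^{N+1}\times H^{N+1/2}$ and $\|u(0)\|_{H^N}\le\varepsilon\le\varepsilon_0$, then the solution of (1.1) exists for
$$|t|\le\varepsilon^{-8+\delta},$$
and $\|u(t)\|_{H^r}\le C\varepsilon$ on this interval.

**Theorem 2.** The same statement holds with $N=r=3$ for $|t|\le\varepsilon^{-3+\delta}$.

Theorem 2 has exactly the hypotheses of [IT1, Theorem 3] on the line. In Theorem 1 the regularity $N$ depends on δ. I do not reach the endpoint $\delta=0$, and neither theorem covers the periodic case.

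### Method

System (1.1) has quadratic terms, a normal form that is singular at frequency zero, and no phase rotation symmetry. The proof of Theorem 1 has three steps.

1. The quadratic symbol is bounded by the square root of the resonance function. This gives an $L^6$ bound on intervals of length almost $\varepsilon^{-4}$, with no normal form (§3).
2. Approximate local conservation laws and an interaction Morawetz estimate control $\|u\|_{H^r}$ (§§4–5). This step follows the scheme of [IT2, IT3].
3. The same conservation laws provide a monotone weight for a Kato-type smoothing estimate. This estimate compensates for the loss of derivatives in the first two steps (§§6–7).

The last step uses arclength coordinates, as in [AM], and a reduction by descending orders, in the spirit of [AB, BD].

### Results used

Besides standard harmonic analysis, we use the following.

**Local theory** ([ABZ]; [dPN, Theorem 1.2]; see also [IT1]). System (1.1) is locally well posed in $H^{s+1/2}\times H^s$ for $s>5/2$. The solution continues as long as $(\eta,\psi_x)$ is bounded in $C^3\times C^1$. In particular it continues while $\|u\|_{H^3}$ is small, since $\|\eta\|_\infty$ then grows at most linearly.

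**Strichartz estimates** [KPV]. With $\omega(\xi)=|\xi|^{3/2}$,
$$\|e^{-it\omega(D)}f\|_{L^6_{t,x}}\lesssim\||D|^{1/12}f\|_2,\qquad \|e^{-it\omega(D)}f\|_{L^4_tL^\infty_x}\lesssim\||D|^{1/8}f\|_2.\tag{1.2}$$

Theorem 2 also uses the energy estimate of [IT1], stated in §8. By time reversal it suffices to treat $t\ge0$.

## 2. The equation and the bootstrap

Let $H$ be the Hilbert transform, with symbol $-i\operatorname{sgn}\xi$. Write $f^+=f$, $f^-=\bar f$ and $f=\int\hat f(\xi)e^{ix\xi}d\xi$. For signs $\sigma_j$ set
$$m[f_1^{\sigma_1},\dots,f_n^{\sigma_n}]=\int m(\xi)\prod_j\big(\hat f_j(\xi_j)e^{ix\xi_j}\big)^{\sigma_j}d\xi,\qquad \Xi=\sum\sigma_j\xi_j,\quad \Phi=\sum\sigma_j\omega(\xi_j).$$
Differentiation in $x$ multiplies $m$ by $i\Xi$. Differentiation along the flow $e^{-it\omega(D)}$ multiplies it by $-i\Phi$. For three frequencies with $\Xi=0$, convexity gives
$$|\Phi|\gtrsim\mu\lambda^{1/2},\qquad\mu=\min|\xi_j|,\quad\lambda=\max|\xi_j|.\tag{2.1}$$

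Let $z(\alpha)$ parametrize the surface from left to right. Let $F$ be the trace of a decaying holomorphic function in the fluid. Plemelj's formula says that $f=z'F$ satisfies
$$(1+iH)f=-i\mathcal Rf,\qquad \mathcal Rf(\alpha)=\frac1\pi\int\partial_\alpha\log\frac{z(\alpha)-z(\alpha')}{\alpha-\alpha'}\,f(\alpha')\,d\alpha'.\tag{2.2}$$
For $z=x+i\eta$ the quotient is $1+iq$, where $q(x,y)=\int_0^1h(x+t(y-x))\,dt$. The complex gradient of the harmonic extension of a real function χ gives $f=\chi_x-iG\chi$. Hence
$$G\chi=|D|\chi+\operatorname{Re}\mathcal R(\chi_x-iG\chi).\tag{2.3}$$

Expand $\log(1+iq)$. Let $\xi_0$ be the frequency of $f$ and $\xi_1,\dots,\xi_n$ those of $h$. The part $\mathcal R_n$ of degree $n$ in $h$ has symbol $-\frac{2i(-i)^n}{n}\,\Xi\,p_n$, where
$$p_n=\int_{[0,1]^n}\delta_0\Big(\xi_0+\sum_{j\ge1} t_j\xi_j\Big)dt=\frac1{2\xi_1}\int_{[0,1]^{n-1}}\big[\operatorname{sgn}(\ell+\xi_1)-\operatorname{sgn}\ell\big]dt,\qquad \ell=\xi_0+\sum_{j\ge2}t_j\xi_j.\tag{2.4}$$
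The function $p_n$ is symmetric in $\xi_1,\dots,\xi_n$ and vanishes unless $|\Xi|\le\sum_{j\ge1}|\xi_j|$. So the symbol of $\mathcal R_n$ is bounded by 2.

We can therefore solve (2.3) by a Neumann series, whose symbols of degree $n$ are bounded by $C^n$. In particular, for small $\|h\|_{H^1}$,
$$\|G\chi\|_{H^j}\lesssim\|\chi_x\|_{H^j}+\|h\|_{H^j}\|\chi_x\|_{H^1}.\tag{2.5}$$

**Lemma 3.** For small $\|u\|_{H^3}$,
$$u_t+i\omega(D)u=\mathcal N(u)=\sum_{n\ge2}\mathcal N_n,\qquad \mathcal N_n=\sum_\sigma i\,m_n^\sigma[u^{\sigma_1},\dots,u^{\sigma_n}].$$
The symbols are real, homogeneous of degree $3/2$, and bounded by $C^n\max|\xi_j|^{3/2}$. Moreover:

**(a)** $\mathcal N_2=-i\omega(D)\nabla\mathcal H_3$, where $\mathcal H_3=\frac12\int\eta(\psi_x^2-(|D|\psi)^2)$ and ∇ is the real $L^2$ gradient in $u$. On each component of $\{\Xi=0,\ \xi_1\xi_2\xi_3\ne0\}$, the symmetric symbol $\mathsf h$ of $\mathcal H_3$ is a real constant times $|\xi_i|^{-1}|\xi_j\xi_l|^{1/2}$, where $|\xi_i|$ is the largest frequency. Thus, for fixed signs of $\xi_1,\xi_2,\Xi$, the symbol $m_2$ is a constant times a product of powers of $|\xi_1|,|\xi_2|,|\Xi|$. With μ and λ the least and greatest of these three numbers,
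$$|m_2|\lesssim|\Xi|^{3/2}(\mu/\lambda)^{1/2}.\tag{2.6}$$

**(b)** Where $\xi_1\xi_2\xi_3\Xi\neq0$, we have $m_3=b_0+\sum_{i<j}|\sigma_i\xi_i+\sigma_j\xi_j|\,b_{ij}$, with $b_0,b_{ij}$ real, smooth and homogeneous.

*Proof.* We have
$$\mathcal N=|D|(G\psi-|D|\psi)+i|D|^{1/2}(\psi_t-\eta_{xx}),\qquad h=-H\operatorname{Re}u,\quad \psi_x=-H|D|^{1/2}\operatorname{Im}u.$$
The series for $G$ gives the expansion and the bounds.

The substitution $(\eta,\psi)\mapsto(\eta(-x),-\psi(-x))$ sends $\hat u$ to $\overline{\hat u}$ and $\hat{\mathcal N}$ to $-\overline{\hat{\mathcal N}}$. So each $m_n$ may be replaced by its real part.

By (2.4) with $n=1$, the quadratic part of $G\psi$ is $-|D|(\eta|D|\psi)-\partial_x(\eta\psi_x)=\delta\mathcal H_3/\delta\psi$. The quadratic part of $\psi_t$ is $-\delta\mathcal H_3/\delta\eta$. This proves (a).

For (b), formula (2.4) gives
$$p_2=\frac{|\Xi|+|\xi_0|-|\xi_0+\xi_1|-|\xi_0+\xi_2|}{2\xi_1\xi_2}.$$
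Any other intermediate frequency ζ is the output of the quadratic part of $G\psi$. It enters as ζ times a function of $\operatorname{sgn}\zeta$. ∎

### Parameters

We choose the parameters in the following order.

- $\beta=\delta/C_*$, with $C_*$ a large absolute constant.
- An integer $M\ge20/\beta$.
- An integer $J$ and a small $\gamma>0$, both depending only on $M$ (see §§6–7).
- An integer $r\ge J+5+100/\gamma$. Enlarging $r$ in Theorem 1 is harmless.
- An integer $k\ge10(r+M)+1000/\beta$, and $N=k+20$.

Finally ε is small, and
$$\Lambda=\varepsilon^{-\beta},\qquad\Lambda_0=\varepsilon^{-\gamma},\qquad R=\varepsilon^{-200}.$$
Implicit constants may depend on all parameters except ε. We write $X\preceq Y$ for $X\lesssim\Lambda^CY$ with an **absolute** exponent $C$. This notation absorbs powers of $\log(1/\varepsilon)$.

Assume that on $[0,t^*]$, where $t^*\le\varepsilon^{-8+\delta}$,
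$$\|u\|_{H^r}\le C_0\varepsilon,\qquad\|u\|_{H^k}\le\Lambda^{k/2}.\tag{2.7}$$
By continuity and the local theory, Theorem 1 follows if we improve both bounds by a factor 2. Note that (2.7) implies
$$\|1_{|D|\ge\Lambda/2}\,u\|_{H^{r+3}}\lesssim\varepsilon^{100},\qquad\|u\|_{H^{r+3}}\lesssim\Lambda^3\varepsilon.\tag{2.8}$$

## 3. The $L^6$ estimate

**Proposition 4.** Let $\Pi=1_{|D|\le2\Lambda}$. Then $\|\langle D\rangle^r\Pi u\|_{L^6([0,t^*]\times\mathbb R)}^6\preceq\varepsilon^{2+\delta}$.

*Proof.* Let $T=\Lambda^{-C_1}\varepsilon^{-4}$, with $C_1$ a large absolute constant, and let $b=\frac12+\beta$. For functions with frequencies $|\xi|\le2\Lambda$ use the Bourgain norm
$$\|f\|_{X^b}=T^{-1/2}\|\langle T(\tau+\omega(\xi))\rangle^b\tilde f\|_{L^2_{\tau,\xi}},$$
where $\tilde f$ is the space-time Fourier transform.

We use three standard facts, which are the rescaled estimates of [T, §2.6]. After a smooth cutoff to times $|t|\lesssim T$, a free solution is bounded in $X^b$ by the $L^2$ norm of its data. With the same cutoff, the Duhamel integral of $f$ is bounded in $X^b$ by
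$$CT\|f\|_{X^{b-1}}\approx\sup\Big\{\Big|\iint f\bar f_0\Big|:\|f_0\|_{X^{1-b}}\le1\Big\}.$$
Finally, space-time estimates for free solutions transfer to $X^b$.

By (1.2), Bernstein's inequality, and interpolation with $\|f\|_{L^2}\approx T^{1/2}\|f\|_{X^0}$,
$$\|f\|_{L^6}+\|f\|_{L^\infty}\lesssim\Lambda\|f\|_{X^b},\qquad\|f\|_{L^4}\preceq T^{1/8}\|f\|_{X^{1-b}}.\tag{3.1}$$
Here we used $3b/4\le1-b$.

We claim that
$$\Big|\iint\mathcal N_n(f_1,\dots,f_n)\bar f_0\Big|\preceq\|f_0\|_{X^{1-b}}\prod_{j\ge1}\|f_j\|_{X^b}\times\begin{cases}T^{1/4},&n=2,\\(C\Lambda)^nT^{1/2},&n\ge3.\end{cases}\tag{3.2}$$
The norms depend only on $|\tilde f_j|$. So we may assume $\tilde f_j\ge0$ and replace the symbol by any pointwise majorant. For $n\ge3$, put $f_0,\dots,f_3$ in $L^4$ and the other factors in $L^\infty$.

For $n=2$, let Φ be the phase of the three frequencies. By (2.1) and (2.6),
$$|m_2|\preceq|\Phi|^{1/2}\preceq|\Phi|^{1-b}\lesssim\sum_{j=0}^2|\tau_j+\omega(\xi_j)|^{1-b}.$$
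The factor carrying this weight has $L^2$ norm $\lesssim T^\beta\|f_j\|_{X^{1-b}}$, and $T^\beta\le\Lambda^4$. Put the other two factors in $L^4$. This proves (3.2). The weight $(1+|\xi|)^r$ is submultiplicative, so the corresponding bound for the Duhamel integral also holds with $r$ derivatives.

On an interval of length at most $T$, the function $f=\Pi u$ solves
$$f_t+i\omega(D)f=\Pi\mathcal N(f)+e,\qquad\|e\|_{H^r}\lesssim\varepsilon^{100},$$
by (2.8). Regard $e$ as given, and extend it by zero. Since $T^{1/4}\varepsilon=\Lambda^{-C_1/4}$, the cut-off Duhamel map is a contraction on a ball of radius $O(\varepsilon)$ in $\langle D\rangle^{-r}X^b$.

The equation is a Lipschitz ODE on a small ball of $\Pi H^r$, so the fixed point equals $\Pi u$ on the interval. By (3.1), the interval contributes $\preceq\varepsilon^6$. There are at most $1+t^*/T\preceq\varepsilon^{-4+\delta}$ intervals. ∎

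## 4. Approximate local conservation laws

Fix a small absolute constant $c>0$. Consider the intervals $A=\pm[e^{c(j-1)},e^{c(j+1)}]$, $j\in\mathbb Z$, and set $\xi_A=\pm e^{cj}$ and $\lambda_A=|\xi_A|$. Take a smooth real partition of unity $a_A(\xi)=a_0(\xi/\xi_A)$ subordinate to them. Put
$$u_A=a_A(D)u,\quad U_A=\langle\lambda_A\rangle^ru_A,\quad\mathcal A=\{A:R^{-1}\le\lambda_A\le\Lambda\},\quad u^\flat=\sum_{A\in\mathcal A}u_A.$$
The set $\mathcal A$ has $O(\log\frac1\varepsilon)$ elements. Call its two lowest and two highest intervals *extreme*. For these, $\|U_A\|_\infty\lesssim\varepsilon^{100}$. For all others, $u_A=a_A(D)u^\flat$.

A *term of degree n* is a function
$$\int\prod_{j=1}^nu_{A_j}^{\sigma_j}(t,x+y_j)\,d\mathsf M(y),\qquad A_j\in\mathcal A,$$
where $\mathsf M$ is a time-independent complex measure. We use the following vocabulary.

- The *mass* of the term is the total variation of $\mathsf M$.
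- Its *top frequency* is $\lambda=\max\lambda_{A_j}$.
- It is *balanced* if $|\sum\sigma_j\xi_{A_j}|\le Cc\lambda$, with $C$ absolute and independent of $c$. A balanced term has at least two factors of frequency $\approx\lambda$.
- A *form of order d* is the real part of a sum of $O(\log^C\frac1\varepsilon)$ terms, each of mass $\preceq\lambda^d$.

The expression $m[u_{A_1}^{\sigma_1},\dots,u_{A_n}^{\sigma_n}]$ is a term if $m$ agrees on the box $\prod A_j$ with the Fourier transform of a finite measure. We then also speak of the mass of $m$. Mass is submultiplicative and does not increase under linear substitutions.

A *bump of size S* at scales $\mu_j$, in linear coordinates $\zeta_j$, is a symbol supported in $\{|\zeta_j|\lesssim\mu_j\}$ with $|\partial_\zeta^\alpha m|\lesssim S\mu^{-\alpha}$. It has mass $\lesssim S$.

**Lemma 5.** Let $A,A_j\in\mathcal A$. The following hold up to errors of $L^2$ norm at most $\varepsilon^{30}\langle\lambda_A\rangle^{-r}$.

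1. $a_A(D)\mathcal N(u)=\sum_{n\le40}a_A(D)\mathcal N_n(u^\flat)$.
2. For $n\le 40$, each $a_A(D)\,m_n^\sigma[u_{A_1}^{\sigma_1},\dots,u_{A_n}^{\sigma_n}]$ is a term of mass $\preceq\lambda^{3/2}$.

*Proof.* Part 1 follows from Lemma 3, (2.8), Young's inequality, and the bound $\|\langle\xi\rangle^{r+2}(\hat u-\hat u^\flat)\|_{L^1}\lesssim\varepsilon^{100}$.

For part 2, use (2.4) in each occurrence of an operator $\mathcal R_l$. Take for $\xi_1$ the frequency of $h$ that lies in the highest interval. The output of $\mathcal R_l$ then has frequency $O(|\xi_1|)$, so the factor $\Xi/\xi_1$ may be replaced by a product of bumps of total size 1.

The whole symbol is therefore a sum of averages of products of bumps, of total size $\lesssim\lambda^{3/2}$, and factors $\operatorname{sgn}\ell$. Each ℓ is a linear form with bounded coefficients, one of which is $\pm1$. Cut each $\operatorname{sgn}\ell$ off smoothly to $R^{-1}\lesssim|\ell|\lesssim\Lambda$. It then has mass $O(\log\frac1\varepsilon)$.

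The error is supported in slabs $|\ell|\lesssim R^{-1}$. By Cauchy–Schwarz, the Fourier transform of its output is $\preceq R^{-1/2}\prod\|u_{A_j}\|_2$ in $L^1$. It is also $\preceq\prod\|u_{A_j}\|_2$ in $L^\infty$. So the error is $\preceq\varepsilon^{50}\langle\lambda\rangle^{-r}$ in $L^2$. Finally, the expression vanishes unless $\lambda\gtrsim\lambda_A$. ∎

Call $A,B$ *separated* if $|\xi_A-\xi_B|\ge\sqrt c\,\max(\lambda_A,\lambda_B)$. With all space-time norms on $[0,t^*]\times\mathbb R$, define
$$\mathcal T=\sup_{\substack{A,B\in\mathcal A\text{ separated}\\ y\in\mathbb R}}\max(\lambda_A,\lambda_B)^{1/2}\|U_A\,U_B(\cdot+y)\|_{L^2}^2,\qquad\mathcal S=\max_{A\in\mathcal A}\|U_A\|_{L^6}^6 .$$
Proposition 4 gives $\mathcal S\preceq\varepsilon^{2+\delta}$.

In a balanced term of degree five, two of the $\xi_{A_j}$ differ by at least $\sqrt c\,\lambda$, because $\sum\sigma_j\neq0$. By Hölder's inequality, for arbitrary translations of the factors,
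$$\Big\|\prod_{j=1}^5U_{A_j}\Big\|_{L^1}\lesssim\lambda^{-1/4}(\mathcal T\mathcal S)^{1/2}\ \text{ (balanced case)},\qquad\Big\|\prod_{j=1}^nU_{A_j}\Big\|_{L^1}\lesssim\mathcal S\quad(n\ge6).\tag{4.1}$$

**Proposition 6.** For each $A\in\mathcal A$ there is an identity
$$\partial_t\rho_A+\partial_xj_A=S_A,\qquad\rho_A=|u_A|^2+\rho_A',\qquad j_A=\omega'(\xi_A)|u_A|^2+j_A^0+j_A',$$
with the following properties.

1. $j_A^0$ is a quadratic term in $u_A,\bar u_A$ of mass at most $Cc\lambda_A^{1/2}$, with $C$ independent of $c$.
2. $\rho'_A$ and $j'_A$ are forms of orders $0$ and $\frac12$. Their terms have degree 3 or 4, are balanced, and have top frequency $\gtrsim\lambda_A$.
3. $\langle\lambda_A\rangle^{2r}\|S_A\|_{L^1}\preceq\mathcal T+\mathcal S+\varepsilon^{20}$.

*Proof.* Write $a=a_A$. Start with the density $|u_A|^2$, the source $2\operatorname{Re}(\bar u_A\,a(D)\mathcal N)$, and the flux with symbol $\frac{\omega(\xi_1)-\omega(\xi_2)}{\xi_1-\xi_2}$. Taylor's formula at scale $c\lambda_A$ gives property 1.

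If $A$ is extreme, this source already satisfies property 3. For the high intervals this follows from (2.8). For the low ones, $\|a(D)\mathcal N\|_2\lesssim\lambda_A^{1/2}\lesssim\varepsilon^{100}$. So assume that $A$ is not extreme.

Apply Lemma 5(1) and expand into boxes. All nonzero terms are balanced and have top frequency $\gtrsim\lambda_A$. Both properties persist when a factor $u_B$ is replaced by a term of $a_B(D)\mathcal N$. Hence the weight $\langle\lambda_A\rangle^{2r}$ can always be absorbed by replacing each $u_{A_j}$ with $U_{A_j}$.

We keep the exact symbols in the terms that we remove, and use Lemma 5(2) only for the terms left in $S_A$. The errors of Lemma 5 contribute $\preceq\varepsilon^{20}$ to property 3.

**Step 1: a rule for removing terms.** Consider a balanced source term $\operatorname{Re}\,i\,m[\cdots]$ of degree $n$, with $\lambda_{A_n}\approx\lambda$. Enlarge its box by $O(c\lambda)$ in $\xi_n$, and suppose that on the enlarged box:

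- $\partial_nm$ has mass $\lesssim\lambda^{1/2}$;
- $m=\Phi e$ on $\{\Xi=0\}$, where $e=e(\xi_1,\dots,\xi_{n-1})$ has mass $\lesssim1$.

Add $\operatorname{Re}e[\cdots]$ to the density. This replaces $m$ by
$$m-\Phi e=\sigma_n\Xi\int_0^1(\partial_nm-e\,\partial_n\Phi)(\xi_1,\dots,\xi_{n-1},\xi_n-t\sigma_n\Xi)\,dt .$$
The source term thus becomes the $x$-derivative of a form of order $\frac12$, which we move to the flux. We also create sources of higher degree and order $\frac32$, in which one factor $u_B$ of $e[\cdots]$ is replaced by $a_B(D)\mathcal N$.

**Step 2: cubic terms.** Write the cubic source as $\sum_\sigma i\,m^\sigma$ acting on $u^\flat$, with symbols symmetric under permutations of the pairs $(\sigma_j,\xi_j)$. By Lemma 3(a), its integral is $2\,d\mathcal H_3(u^\flat)[i\omega a^2u^\flat]$. So on $\{\Xi=0\}$,
$$m=\Phi e,\qquad e=2\mathsf h\,\frac{\Phi_a}{\Phi},\qquad\Phi_a=\sum\sigma_j\omega(\xi_j)a(\xi_j)^2 .$$

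Order a box so that $\mu=\lambda_{A_1}\le\lambda_{A_2}\le\lambda_{A_3}=\lambda$. Eliminate $\xi_3$ using $\Xi=0$. We claim that
$$|\partial_1^{i}\partial_2^{j}e|\lesssim\mu^{-i}\lambda^{-j}.\tag{4.2}$$
The factor $\mathsf h$ satisfies these bounds. For the quotient there are two cases.

- If $\mu\approx\lambda$ or $\sigma_2=\sigma_3$, then $|\Phi|\gtrsim\lambda^{3/2}$. Both $\lambda^{-3/2}\Phi$ and $\lambda^{-3/2}\Phi_a$ satisfy (4.2).
- Otherwise $\xi_3=\xi_2\pm\xi_1$, and the two high frequencies carry opposite signs σ. By the mean value theorem, $\Phi/(\mu\lambda^{1/2})$ and $\Phi_a/(\mu\lambda^{1/2})$ satisfy (4.2). The first is bounded away from zero by (2.1).

This proves (4.2). So $e$ is real and has mass $\lesssim1$.

Off the hyperplane, $m$ is a sum of products $a(\xi_l)a(\pm\zeta)m_2(\xi_i,\xi_j)$, with $\zeta=\sigma_i\xi_i+\sigma_j\xi_j$. By Lemma 3(a), each is a product of one-variable bumps of total size $\lesssim\lambda_A^{3/2}$. The derivative $\partial_3$ costs $O(\lambda_A^{-1})$. Hence Step 1 removes every cubic term.

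**Step 3: quartic terms.** List the four numbers $\xi_{A_j}$ in increasing order. Suppose that the first and third differ by at least $\sqrt c\,\lambda$, and that the second and fourth do too. Then Cauchy–Schwarz bounds the contribution of the term by $\preceq\mathcal T$, and we leave it in $S_A$. We also leave there the terms containing an extreme interval, which are negligible.

In each remaining term, after relabeling, $\xi_1,\xi_2,\xi_3=\xi_*+O(\sqrt c\,\lambda)$ for some $\xi_*$. Since the term is balanced,
$$\xi_4=n_*\xi_*+O(\sqrt c\,\lambda),\qquad n_*=-\sigma_4(\sigma_1+\sigma_2+\sigma_3)\in\{\pm1,\pm3\}.$$
So all four frequencies are comparable to λ, and
$$\Phi=\sigma_4(|n_*|^{3/2}-n_*)\,\omega(\xi_*)+O(\sqrt c\,\lambda^{3/2}).\tag{4.3}$$

Absorb the cutoffs $a_{A_j}$ into the symbol. The term becomes $\operatorname{Re}\,i\,m$ acting on $u^\flat$, with $m$ real. We claim that $m$ is a sum of real bumps of the following type:

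> size $\mu\lambda^{1/2}$, scale $\mu\lesssim\lambda$ in one variable $\sigma_i\xi_i+\sigma_j\xi_j$, and scale λ in three complementary variables $\xi_l$.

For terms coming from $\mathcal N_3$, decompose the absolute values in Lemma 3(b) dyadically. For terms created in Step 2, use (4.2) and Lemma 3(a), with $\mu=\lambda_B$ the frequency of the substituted factor. This proves the claim.

Bumps with $\mu<R^{-1}$ have total mass $\preceq R^{-1}$ and are left in $S_A$. We treat the others one at a time. Each has first derivatives of mass $\lesssim\lambda^{1/2}$. So we only need to divide by Φ on $\{\Xi=0\}$. We can then expand $u^\flat$ into boxes again and apply Step 1.

If $n_*\ne1$, then $|\Phi|\approx\lambda^{3/2}$ by (4.3), and the division is immediate.

If $n_*=1$, relabel so that $\sigma=(+,-,+,-)$. Let $\tau_1=(12)(34)$ and $\tau_2=(14)(23)$. Since $m$ is real, replacing $m$ by $-m\circ\tau_i$ does not change the real part of the term. So we may replace $m$ by
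$$\tfrac14\big(m-m\circ\tau_1-m\circ\tau_2+m\circ\tau_1\tau_2\big).$$

On $\{\Xi=0\}$ use the coordinates $\xi_1$, $\zeta=\xi_1-\xi_2$ and $\zeta'=\xi_1-\xi_4$. The $\tau_i$ change ζ and ζ′ only by signs. So the new symbol restricts to a bump of size $\mu\lambda^{1/2}$, with scales μ and λ in ζ and ζ′, in one order or the other. It vanishes on $\{\zeta=0\}$ and on $\{\zeta'=0\}$, which are fixed pointwise by $\tau_1$ and $\tau_2$ respectively. Therefore
$$\frac m{\zeta\zeta'}=\iint_{[0,1]^2}(\partial_\zeta\partial_{\zeta'}m)(\xi_1,t\zeta,t'\zeta')\,dt\,dt'$$
is a bump of size $\lambda^{-1/2}$. On the other hand,
$$\frac\Phi{\zeta\zeta'}=\iint_{[0,1]^2}\omega''(\xi_1-t\zeta-t'\zeta')\,dt\,dt'\approx\lambda^{-1/2},$$
and this function is smooth at scale λ. So $e=m/\Phi$ has mass $\lesssim1$.

**Step 4: higher terms.** The remaining sources are balanced, of order $\frac32$, and of degree at least five. By (4.1) they contribute $\preceq\mathcal T+\mathcal S$. ∎

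## 5. The $H^r$ bound

In this section only, multiply $\rho_A,j_A,S_A$ by $\langle\lambda_A\rangle^{2r}$. Then
$$\|\rho_A-|U_A|^2\|_{L^1_x}\preceq\varepsilon^3.\tag{5.1}$$

Let $A,B$ be separated, let $\lambda=\max(\lambda_A,\lambda_B)$, and translate all quantities with index $B$ by $y$. The functional
$$I=\iint_{x>x'}\rho_A(x)\rho_B(x')\,dx\,dx'$$
satisfies $|I|\lesssim\varepsilon^4$ and
$$\dot I=\int(j_A\rho_B-\rho_Aj_B)\,dx+O\big(\varepsilon^2\|S_A\|_{L^1_x}+\varepsilon^2\|S_B\|_{L^1_x}\big).$$

Integrate in time. The quartic part of the first integral gives
$$\big(\omega'(\xi_A)-\omega'(\xi_B)\big)\|U_AU_B(\cdot+y)\|_{L^2}^2,$$
with an error of at most $Cc\,\mathcal T$, where $C$ is independent of $c$. Moreover,
$$|\omega'(\xi_A)-\omega'(\xi_B)|\ge\tfrac34\sqrt c\,\lambda^{1/2}.$$

The rest of the integrand is a form of order $\frac12$ and degree at least five. Only its balanced terms have nonzero integral in $x$, so (4.1) applies. Take the supremum over $A,B,y$ and absorb $Cc\,\mathcal T$. We get
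$$\mathcal T\preceq\varepsilon^4+(\mathcal T\mathcal S)^{1/2}+\mathcal S+\varepsilon^2\mathcal T .$$
Hence $\mathcal T\preceq\varepsilon^4+\mathcal S\preceq\varepsilon^{2+\delta}$. For $C_*$ large, Proposition 6 now gives
$$\sum_{A\in\mathcal A}\|S_A\|_{L^1}\le\varepsilon^{2+\delta/2}.\tag{5.2}$$

By (5.1) and (5.2), $\sum_{\mathcal A}\|U_A(t)\|_2^2$ changes by $o(\varepsilon^2)$ on $[0,t^*]$. Lower frequencies are controlled by $\mathcal H$, and higher ones by (2.8). So $\|u(t)\|_{H^r}\le C_r\varepsilon$, with $C_r$ independent of $C_0$. Taking $C_0=2C_r$ improves the first bound in (2.7).

## 6. A pointwise majorant

We return to the unweighted $\rho_A,j_A,S_A$. Write $X\lessapprox Y$ for $X\lesssim\Lambda_0^{C}Y$, where $C$ **depends only on M**.

The constructions in §7 have a length that depends only on $M$. Let $J$ bound the number of derivatives they place on coefficients. Pointwise bounds on derivatives below are needed only up to that order.

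Let $K(x)=\langle x\rangle^{-1}\langle x/R\rangle^{-1}$. Then $\|K\|_1\lessapprox1$ and $|K^{(j)}|\lesssim K$. Also $K*K\le2\|K\|_1K(\cdot/2)\lessapprox K$, and
$$\int\frac{|f(y)|}{\langle x-y\rangle}\,dy\lesssim K*|f|(x)+\varepsilon^{100}\|f\|_2.\tag{6.1}$$

For each term of each $\rho_A'$ and $j_A$, take the $y_1$- and $y_2$-marginals of $|\mathsf M|$, normalized to be probability measures. Let ϖ be the average of these $O(\log^C\frac1\varepsilon)$ measures. As in Rubio de Francia's iteration, put $\Theta=\sum_{n\ge0}2^{-n}\varpi^{*n}$, so that $\varpi*\Theta\le2\Theta$. Define
$$\rho=K*\Theta*\sum_{\mathcal A}|u_A|^2,\qquad\varrho=\rho+\varepsilon^{40},\qquad g=\int_{-\infty}^xK*\Theta*\sum_{\mathcal A}\rho_A.$$
Then $\varrho+|g|\lessapprox\varepsilon^2$, and
$$K*\varrho\lessapprox\varrho,\qquad K*\varrho^{1/2}\lessapprox\varrho^{1/2},\qquad\rho(x)\lesssim\langle x-y\rangle^2\rho(y).\tag{6.2}$$

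In each term of $\rho_A'$ or $j_A$, bound the product of the first two factors by the sum of their squares. Bound the other factors by $O(\varepsilon)$. After convolution with $K*\Theta$, the terms of degree at least three contribute $O(\varepsilon^{1/2}\rho)$. The quadratic fluxes contribute $\lessapprox\rho$ if $\lambda_A\le\Lambda_0$, and $O(\varepsilon^{100})$ otherwise, by the choice of $r$. Thus
$$g_x=(1+O(\varepsilon^{1/2}))\rho,\qquad|\partial_x^jg|\lesssim\rho\ \ (j\ge1),\qquad|g_t|\lessapprox\varrho+\varsigma(t),\tag{6.3}$$
where $\varsigma=\sum_A\|S_A\|_{L^1_x}$. By (5.2), $\int_0^{t^*}\varsigma\le\varepsilon^2$.

We use four classes of coefficients.

- $\mathcal L$ is the span, with constant coefficients, of $h,Hh,\psi_x,H\psi_x$ and their $x$-derivatives.
- $\mathcal Q$ consists of the functions $f$ with $|\partial_x^jf|\lessapprox\varrho$ and $\|\partial_x^jf\|_2\lesssim1$.
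- $\mathcal C=\mathcal L+\mathcal Q$.
- $\mathcal C'=\partial_x\mathcal L+\mathcal Q$.

**Lemma 7.**

1. Functions in $\mathcal C$ and their derivatives are $\lessapprox\varrho^{1/2}$. Hence $\mathcal C\cdot\mathcal C\subset\mathcal Q$, and smooth functions of $h$ that vanish to second order at $0$ lie in $\mathcal Q$.
2. $H\mathcal Q\subset\mathcal Q$.
3. If $\chi_x\in\mathcal C$, then $G\chi-|D|\chi\in\mathcal Q$.

*Proof.* (1) Elements of $\mathcal L$ are sums of homogeneous multipliers $p(D)$ of nonnegative order applied to $u^\pm$. For $\lambda_A\le\Lambda_0$, the kernel of $p(D)$ localized to $A$ is $\lessapprox\lambda_A\langle\lambda_Ax\rangle^{-2}\lessapprox K$. So $|p(D)u_A|^2\lessapprox\rho$. All other frequencies contribute $O(\varepsilon^{100})$.

(2) We have
$$|Hf(x)|\lesssim\sup_{|y-x|\le1}|f'(y)|+\int\langle x-y\rangle^{-1}|f(y)|\,dy.$$
Apply (6.1) and (6.2).

(3) We first show that
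$$|\partial_x^jq(x,y)|\lessapprox\varrho(x)^{1/2}\langle x-y\rangle^{-1}\qquad(j\ge1).$$
For $|x-y|\le1$ this follows from the definition of $q$ and (6.2). For $|x-y|\ge1$, (6.1) gives $|q|\lessapprox\varrho(x)^{1/2}$. Then use induction on
$$(x-y)\partial_x^jq=h^{(j-1)}(x)-j\partial_x^{j-1}q.$$

Let $f=\chi_x-iG\chi$ and $L=\sup|f|/\varrho^{1/2}<\infty$. The kernel bound, (6.1) and (6.2) give $|\partial_x^j\mathcal Rf|\lessapprox(1+L)\varrho$. By (2.3), $L\lessapprox1+\varepsilon L$. Hence $L\lessapprox1$, which proves the pointwise bounds. The $L^2$ bounds follow from (2.5). ∎

## 7. The $H^k$ bound

### 7.1 Geometric identities

Let $s=\int_0^x\sqrt{1+h^2}$ be arclength and $\theta=\arctan h$, so that $\kappa=\theta_s$. Let $v$ be the complex velocity on the surface, and let $D_t=\partial_t+(\operatorname{Re}v)\partial_x$.

The pressure on the surface is $-\kappa$. So we may define real functions $\mathfrak m,\mathfrak n,\mathfrak a$ by
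$$v_s=(\mathfrak m+i\mathfrak n)e^{i\theta},\qquad D_tv=(\kappa_s+i\mathfrak a)e^{i\theta}.$$
From $D_tz=v$ and $z_s=e^{i\theta}$ we get
$$\begin{gathered}{}[D_t,\partial_s]=-\mathfrak m\partial_s,\qquad D_t\theta=\mathfrak n,\qquad D_t\kappa=\mathfrak n_s-\mathfrak m\kappa,\\ D_t(\mathfrak m+i\mathfrak n)=(\partial_s+i\kappa)(\kappa_s+i\mathfrak a)-(\mathfrak m+i\mathfrak n)^2.\end{gathered}\tag{7.1}$$
In the coordinates $(t,s)$ we have $D_t=\partial_t+\mathfrak b\partial_s$, with $\mathfrak b$ bounded and $\mathfrak b_s=\mathfrak m$.

The function $F=\bar v=(\psi_x-iG\psi)/(1+ih)$ is the trace of a holomorphic function. Let $\dot F$ be the trace of the time derivative of that function. Bernoulli's law gives
$$\dot F=\frac{\chi_x-iG\chi}{1+ih},\qquad\chi=\kappa-\tfrac12|v|^2.$$
With $\partial_z=e^{-i\theta}\partial_s$,
$$D_t\partial_z^jF=\partial_z^j\dot F+v\,\partial_z^{j+1}F.\tag{7.2}$$

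These formulas, (1.1) and Lemma 7 show that
$$\theta,v\in\mathcal C,\qquad\kappa,\mathfrak m,\mathfrak n,\mathfrak a\in\mathcal C',\qquad D_t\mathcal L\subset\mathcal C',\qquad(\partial_s-\partial_x)\mathcal C\subset\mathcal Q.\tag{7.3}$$
For the third inclusion, note that $h_t$ and $\psi_{xt}$ lie in $\partial_x\mathcal C$, and that $H\mathcal C'\subset\mathcal C'$.

By (2.5) and Moser's inequalities,
$$\|\partial_s^j(\kappa,\mathfrak m,\mathfrak n,\mathfrak a)\|_2+\|\partial_z^j(F,\dot F)\|_2\lesssim\|u\|_{H^{j+3}}.\tag{7.4}$$

From now on, Fourier multipliers and Sobolev norms refer to the variable $s$, except for norms of $u$. Put
$$\nu=\|u(t)\|_{H^{k-M}},\qquad M'=M+20.$$
Write $f\equiv f'$ if $\|f-f'\|_{H^2}\lesssim\nu$. Call an operator *smoothing* if it maps $H^{-M'}$ to $H^2$ with norm $O(1)$. For $j\le k+10$, the functions in (7.4) have $H^{-M'}$ norm $O(\nu)$. So smoothing operators send them to functions $\equiv0$.

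For a multiplier $p$ in the usual class $S^m$ and a coefficient $\mathfrak c$, Taylor's formula gives
$$[p(D),\mathfrak c]=\sum_{1\le j<n}\frac1{j!}(D^j\mathfrak c)\,p^{(j)}(D)+\text{an operator of order }m-n.\tag{7.5}$$
The remainder is controlled by a Sobolev norm of $\mathfrak c_s$. We always take $n$ large enough that it is smoothing.

Let $P$ be a smooth multiplier equal to 0 for $\xi\le1$ and to 1 for $\xi\ge2$. By (7.5), $[P,\mathfrak c]$ and $[P,D_t]$ are smoothing.

**Lemma 8.** Let $\mathfrak c\in\mathbb C+\mathcal C$ and $j\le k+10$. Then $P(\mathfrak c\,\partial_z^jF)\equiv0$ and $P(\mathfrak c\,\partial_z^j\dot F)\equiv0$.

*Proof.* Use (2.2) in the parameter $s$. The kernel is $\frac1\pi\partial_s\log(1+Q)$, where $Q(s,s')$ is the average of $e^{i\theta}-1$ between $s'$ and $s$.

By Minkowski's inequality, $\|(\partial^\alpha Q)(\cdot+y,\cdot)\|_2\lesssim1$ uniformly in $y$. Differentiating $(s-s')Q=\int_{s'}^s(e^{i\theta}-1)$ improves this to $O(\langle y\rangle^{-1})$ when $|\alpha|\ge1$. These derivatives are also bounded. So the kernel and its derivatives up to order $M'+2$ lie in $L^2(\mathbb R^2)$, and $\mathcal R$ is smoothing.

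Let $f=e^{i\theta}\partial_z^jF$. By (2.2), $1_{D>0}f\equiv0$. With $\mathfrak c'=\mathfrak ce^{-i\theta}$ we also have
$$P(\mathfrak c'1_{D<0}f)=[P,\mathfrak c']1_{D<0}f\equiv0.$$
The same argument applies to $\dot F$. ∎

### 7.2 The top-order system

Give $\partial_s,\kappa,\mathfrak m,\mathfrak n,\mathfrak a$ the weights $1,1,\frac32,\frac32,2$. By (7.1), $D_t$ raises the weight of a differential monomial in $\kappa,\mathfrak m,\mathfrak n$ by $\frac32$.

The functions $\Gamma_j=e^{i(j+2)\theta}\partial_z^{j+1}F$ satisfy
$$\Gamma_0=\mathfrak m-i\mathfrak n,\qquad\Gamma_{j+1}=(\partial_s-i(j+2)\kappa)\Gamma_j.$$
Lemma 8 and (7.2) give $P\Gamma_j\equiv0$ and $PD_t\Gamma_j\equiv0$ for $j\le k+5$. Thus
$$P\partial_s^j\mathfrak m\equiv iP\partial_s^j\mathfrak n+P(\cdots),\qquad P\partial_s^{j+1}\mathfrak a\equiv-iP\partial_s^{j+2}\kappa+P(\cdots),\tag{7.6}$$
where the dots are sums of nonlinear monomials of the same weight.

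Consider a nonlinear monomial of weight at most $k+4$. If no factor has more than $k-M'$ derivatives, the monomial is $\equiv0$. To see this, put the factors with at most $M'$ derivatives in $L^\infty$. If at most one factor remains, use (7.4). If several remain, apply the Gagliardo–Nirenberg product inequality to the bounded functions $\partial_s^{M'}(\kappa,\mathfrak m,\mathfrak n,\mathfrak a)$. This gives the bound $C\|u\|_{H^{k+9-M'}}\lesssim\nu$.

Otherwise the monomial is $\mathfrak c\,\partial_s^jf$, where $\mathfrak c$ is a monomial of weight between 1 and $M'+4$. Its image under $P$ is $\equiv\mathfrak cP\partial_s^jf$. If $f$ is $\mathfrak m$ or $\mathfrak a$, substitute (7.6) and repeat.

In each new nonlinear term, the weight of the highest factor drops by at least 1, so the process ends. We are left with terms $\mathfrak cP\partial_s^j\kappa$ and $\mathfrak cP\partial_s^j\mathfrak n$ of the original total weight.

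Choose a smooth odd function Ω with $\Omega'>0$ and $\Omega(\xi)=\xi^{3/2}$ for $\xi\ge1$. Put
$$Y_1=P\partial_s^k\kappa,\qquad Y_2=P\partial_s^{k+1}\mathfrak n,\qquad w_\pm=Y_2\pm i\Omega(D)Y_1 .$$
By (7.1) and (7.6),
$$D_tY_1\equiv Y_2+\cdots,\qquad D_tY_2\equiv-\Omega(D)^2Y_1+\cdots,$$
where the dots are terms of the kind just described.

In the resulting equation for $w=(w_+,w_-)$, a coefficient of weight $d$ multiplies an operator of order $\frac32-d$. The only nonconstant monomial with $d<\frac32$ is κ.

For a class $\mathcal X$ of coefficients, let $\Psi^m(\mathcal X)$ denote the finite sums of operators $\mathfrak c\,E\,p(D)$, where $\mathfrak c\in\mathcal X$, $p\in S^m$, and $E$ is a constant $2\times2$ matrix. Put
$$\Sigma=\operatorname{diag}(1,-1),\qquad\mathcal P=D_t+\tfrac12\mathfrak m-i\Sigma\Omega(D).$$
By (7.3) and (7.5), there is a constant matrix $E$ such that
$$\mathcal Pw\equiv\kappa E\,\Omega'(D)w+\Psi^0(\mathcal C')w.\tag{7.7}$$

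The functions $\kappa,\mathfrak m,\mathfrak n$ are real, so their positive frequencies determine their norms. By (7.6), $\|(\kappa,\mathfrak m,\mathfrak n)\|_{H^k}\lesssim\|w\|_2+\nu$. Now use $\theta_s=\kappa$, $v_s=(\mathfrak m+i\mathfrak n)e^{i\theta}$ and $\partial_x=\sec\theta\,\partial_s$. Moser's inequalities give
$$\|u\|_{H^k}\lesssim\|w\|_2+\nu.\tag{7.8}$$

### 7.3 Removing the linear coefficients

**Lemma 9.** There is $Z\in w+\Psi^0(\mathcal C)w$ such that $\mathcal PZ\equiv\Psi^0(\mathcal Q)w$.

*Proof.* The spectrum of $w$ lies in $[1,\infty)$, so division by Ω is harmless.

Split $E=E^{d}+E^{o}$ into its diagonal and off-diagonal parts. Choose $E_2$ with $i[\Sigma,E_2]=E^{o}$, and put
$$w^1=e^{\theta\Sigma E^{d}}\big(w+\kappa E_2(\Omega'/\Omega)(D)w\big).$$
Modulo $\Psi^0(\mathcal C')$, commuting $\mathcal P$ with the inner correction gives $-\kappa E^o\Omega'(D)$. Commuting it with the exponential gives $-e^{\theta\Sigma E^d}\kappa E^d\Omega'(D)$. By (7.7),
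$$\mathcal Pw^1\equiv\Psi^0(\mathcal C')w.$$

Now consider a term $\ell_xE\,p(D)w$ on the right side, with $\ell\in\mathcal L$, $p\in S^m$ and $m\le0$. Define $\mathcal G$ as follows.

- If $E$ is diagonal, put $\mathcal G=\ell\,\Sigma E\,(p/\Omega')(D)$.
- If $E$ is off-diagonal, put $\mathcal G=\ell_xE'(p/\Omega)(D)$, where $i[\Sigma,E']=E$.

In both cases, (7.3) and (7.5) give
$$[\mathcal P,\mathcal G]w\equiv-\ell_xE\,p(D)w+\Psi^{m-1/2}(\mathcal C')w+\Psi^0(\mathcal Q)w.$$
This uses $D_t\ell\in\mathcal C'$. Also $\mathcal G\mathcal Pw\equiv\Psi^0(\mathcal Q)w$, by (7.7) and $\mathcal C\cdot\mathcal C\subset\mathcal Q$.

So adding $\mathcal Gw$ to the unknown lowers the order of the term with linear coefficient by $\frac12$. After $2M'+4$ rounds, all such terms are smoothing. ∎

### 7.4 The weighted energy

By (6.2), the weights ρ and $\varrho$ are comparable to constants on unit intervals and vary at most polynomially. Multipliers in $S^0$ have kernels that decay rapidly away from the origin. They are therefore bounded on $L^2(\rho\,ds)$ and $L^2(\varrho\,ds)$.

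The coefficients of $Z-w$ are $\lessapprox\varepsilon$. So $Z$ and $w$ have comparable norms in $L^2$ and in $L^2(\varrho\,ds)$. Also $\|Z\|_{H^{-M'}}\lesssim\nu$.

Define
$$\mathcal E=\int(1+g)|Z_+|^2+(1-g)|Z_-|^2\,ds\approx\|w\|_2^2 .$$
Since $\frac d{dt}\int f\,ds=\int(D_t+\mathfrak m)f\,ds$,
$$\dot{\mathcal E}=\langle i[g,\Omega(D)]Z,Z\rangle+\langle(D_tg)\Sigma Z,Z\rangle+2\operatorname{Re}\langle(1+g\Sigma)\mathcal PZ,Z\rangle .$$

Let $\Upsilon=\sqrt{\Omega'}(D)$. By (7.5),
$$i[g,\Omega(D)]=-\Upsilon g_s\Upsilon+\sum_{j\ge2}(\partial_s^jg)\,p_j(D)+\text{smoothing},$$
where the sum is finite and $p_j\in S^0$. By (6.3) and Lemma 9, there is $C_2=C_2(M)$ such that
$$\dot{\mathcal E}\le-\frac12\int\rho|\Upsilon Z|^2+\Lambda_0^{C_2}\Big(\int\rho|Z|^2+(\varepsilon^{40}+\varsigma)\mathcal E\Big)+C\nu\mathcal E^{1/2}.$$

Split $Z$ smoothly at the frequency $\Lambda_1=\Lambda_0^{3C_2}$. The high-frequency cutoff times $\Lambda_1^{1/4}\Upsilon^{-1}$ is bounded in $S^0$. The low part of $Z$ has $L^2$ norm $\lesssim\min(\Lambda_1^{M'}\nu,\mathcal E^{1/2})$. Hence
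$$\int\rho|Z|^2\lesssim\Lambda_1^{-1/2}\int\rho|\Upsilon Z|^2+\Lambda_1^{M'}\nu\,\mathcal E^{1/2}.$$
The first term on the right is absorbed by the negative term in $\dot{\mathcal E}$.

Choose $\gamma=\gamma(M)$ so small that $\Lambda_0^{C_2}\Lambda_1^{M'}\le\varepsilon^{-1}$, and that all earlier losses in $\lessapprox$ are at most $\varepsilon^{-1/4}$. Then
$$\dot{\mathcal E}\lesssim(\varepsilon^{39}+\varepsilon^{-1}\varsigma)\mathcal E+\varepsilon^{-1}\nu\,\mathcal E^{1/2}.$$

We have $t^*\le\varepsilon^{-8}$, $\int\varsigma\le\varepsilon^2$ and $\mathcal E(0)\lesssim\varepsilon^2$. Let $\mathcal U=\sup_{[0,t^*]}\|u\|_{H^k}$. Gronwall's inequality, (7.8), and interpolation with $\|u\|_2\le1$ give
$$\mathcal U\lesssim\varepsilon+\varepsilon^{-9}\sup\nu\lesssim1+\varepsilon^{-9}\,\mathcal U^{1-M/k}.$$
Hence $\mathcal U\lesssim\varepsilon^{-9k/M}\le\Lambda^{9k/20}$. This improves the second bound in (2.7) and completes the proof of **Theorem 1**. ∎

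## 8. Proof of Theorem 2

We combine a cubic energy estimate with a Strichartz estimate, as Zheng [Z] did for gravity waves.

Let $\alpha+W$ be the conformal parametrization of the surface and $Q$ the complex potential. Put $X=\alpha+\operatorname{Re}W$ and $\mathsf R=Q_\alpha/(1+W_\alpha)=F\circ X$. Set
$$\mathsf A=\|W_\alpha\|_\infty+\||D|^{-1/2}\mathsf R\|_{\dot B^0_{\infty,1}},\qquad\mathsf B=\||D|^{1/2}W_{\alpha\alpha}\|_\infty+\|\mathsf R_\alpha\|_\infty .$$
When $\mathsf A\ll1$, these dominate the control norms of [IT1]. Then [IT1, Proposition 4.1] provides an energy with
$$\mathsf E\approx\|W_\alpha\|_{\dot H^3}^2+\|\mathsf R\|_{\dot H^{5/2}}^2,\qquad\dot{\mathsf E}\lesssim\mathsf A\mathsf B\,\mathsf E.\tag{8.1}$$
For small solutions, $X'-1$ is small in $H^3$. The change of variables gives $\mathcal H+\mathsf E\approx\|u\|_{H^3}^2$.

Assume $\|u\|_{H^3}\le C_0\varepsilon$ on $[0,t^*]$, where $t^*\le T=\varepsilon^{-3+\delta}$. In this section $\lessapprox$ hides only powers of $\log\frac1\varepsilon$. Put $n(t)=\|u\|_{C^{7/4}}+\varepsilon^2$.

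**Step 1: $\mathsf A+\mathsf B\lessapprox n$.** Splitting at frequency $\varepsilon^4$ gives
$$\|Hf\|_{C^{7/4}}\lessapprox\|f\|_{C^{7/4}}+\varepsilon^2\|f\|_2.$$
We have $h=-H\operatorname{Re}u$ and $\log(1+W_\alpha)=(H+i)(\theta\circ X)$. Hence $\|W_\alpha\|_{C^{7/4}}\lessapprox n$.

By (2.3), $F=\psi_x-i|D|\psi+O_{H^2}(\varepsilon^2)$. So $\|\mathsf R\|_{C^1}\lesssim n$.

It remains to bound the dyadic pieces of $|D|^{-1/2}\mathsf R$ at frequencies $\mu\le1$. Write $\mathsf R=Q_\alpha-\mathsf RW_\alpha$. The product is $O(\varepsilon^2)$ in $L^1$, so it contributes $O(\mu^{1/2}\varepsilon^2)$.

The function $\operatorname{Re}Q=\psi\circ X$ has $\frac12$-Hölder seminorm $\lesssim\|u\|_\infty$ and $\dot H^{1/2}$ norm $\lesssim\varepsilon$. So $Q_\alpha$ contributes $O(\min(n,\mu^{1/2}\varepsilon))$. Summing over μ completes the step.

**Step 2: a normal form.** Let $\mathcal B$ be the quadratic expression with symbols
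$$\frac{m_2^\sigma}{\Phi-\omega(\Xi)}\,1_{\min(|\xi_1|,|\xi_2|)\ge\varepsilon^2}.$$
By (2.1) and (2.6), these symbols are $O\big((\max|\xi_j|/\min|\xi_j|)^{1/2}\big)$. Young's inequality gives, for $p\ge0$,
$$\|\mathcal B(f,f')\|_{H^p}\lessapprox\|f\|_{H^{p+1/2}}\|f'\|_{H^{p+1/2}}.$$

By (2.6), the part of $\mathcal N_2$ with an input frequency below $\varepsilon^2$ is $O(\varepsilon^4)$ in $H^1$. Also $\|\mathcal N\|_{H^{3/2}}\lesssim\varepsilon^2$ and $\|\mathcal N-\mathcal N_2\|_{H^{3/2}}\lesssim\varepsilon^3$. So $u'=u+\mathcal B(u,u)$ satisfies
$$\|u'-u\|_{H^{5/2}}\lessapprox\varepsilon^2,\qquad\|(\partial_t+i\omega(D))u'\|_{H^1}\lessapprox\varepsilon^3.$$

**Step 3: dispersion.** Let $u'_\lambda$, $\lambda\ge1$, be the inhomogeneous dyadic pieces of $u'$. On each interval of length $\varepsilon^{-2}\lambda^{-3/2}$, Duhamel's formula and (1.2) give
$$\|u'_\lambda\|_{L^4L^\infty}\lessapprox\varepsilon\lambda^{1/8-5/2}.$$
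Summing fourth powers over these intervals,
$$\|u'_\lambda\|_{L^4([0,t^*];L^\infty)}\lessapprox\varepsilon^{3/2}T^{1/4}\lambda^{-2}.$$
Hence $\|n\|_{L^4}\lessapprox\varepsilon^{3/2}T^{1/4}$, and
$$\int_0^{t^*}\mathsf A\mathsf B\,dt\lessapprox\varepsilon^3T=\varepsilon^\delta .$$
By (8.1) and conservation of $\mathcal H$, we get $\|u\|_{H^3}\le C\varepsilon$ with $C$ independent of $C_0$. This closes the bootstrap. ∎
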